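\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{example}{Example}
\newtheorem*{definition*}{Definition}
\newtheorem*{convention*}{Convention}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\si{\sigma}
\def\ep{\varepsilon}
\def\de{\delta}
\def\la{\lambda}
\def\ga{\gamma}
\def\fg{\mathfrak{g}}
\def\fp{\mathfrak{p}}
\def\cK{\mathcal{K}}
\def\cC{\mathcal{C}}
\def\acts{\circlearrowleft}
\def\cq{{/\!\!/}}
\let\on=\operatorname
\def\dist{\on{dist}}

\title{Smooth lifts of curves from orbit spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Orbit spaces, smooth lifts, sums of squares, hyperbolic polynomials}
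\subjclass[2020]{22E45, 57S15, 14L24, 26E10}

\begin{document}

\begin{abstract}
Let a compact Lie group $G$ act orthogonally on $V$, and let $\si:V\to\R^n$ be given by a
minimal system of homogeneous generators of the invariants, of degrees at most $d$.
Parusi\'nski and Rainer proved that $C^d$-curves in $\si(V)$ have $C^1$-lifts over $\si$.
We prove that every $C^\infty$-curve has a $C^\infty$-lift if and only if all slice
representations have connected orbits. If this condition fails, then for each modulus of
continuity $\omega$ some $C^\infty$-curve has no $C^{1,\omega}$-lift. For every representation,
$C^{2d}$-curves have twice differentiable lifts. In particular, a nonnegative smooth function
of one variable is a sum of two squares of smooth functions, and a smooth curve of hyperbolic
polynomials is the characteristic polynomial of a smooth curve of symmetric matrices.
\end{abstract}

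\maketitle

\section{Introduction and main results}

\subsection{Sums of squares and hyperbolic polynomials}
Two classical problems show the phenomenon studied in this paper.

\begin{example}\label{ex:1}
To write a function $f\ge0$ of one variable as a sum of $m$ squares is to lift it over the
invariant $\|x\|^2$ of $\on{O}(m)\acts\R^m$. The cases $m=1$ and $m=2$ are very different.
\begin{enumerate}
\item For each modulus of continuity $\omega$ there is a $C^\infty$-function $f\ge 0$ with no
square root of class $C^{1,\omega}$ \cite{BBCP}.
\item If $f$ is $C^{2k}$, then it is a sum of two squares of $C^k$-functions \cite{Bony}.
The decomposition depends on $k$, so this does not settle the $C^\infty$ case.
\end{enumerate}
Similarly, the roots of a smooth curve of hyperbolic (that is, monic and real rooted) polynomials
can be chosen Lipschitz \cite{Bronshtein} and even twice differentiable \cite{COP}, but in
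general not $C^{1,\omega}$. Instead of the roots one may ask for a curve of symmetric matrices
with the given characteristic polynomial. If the coefficients are polynomials, then there is a
polynomial solution \cite{Hanselka}; this implies the Helton--Vinnikov theorem \cite{HV}.
\end{example}

We shall see that the difference is caused by disconnected orbits, and that there is no other
obstruction.

\subsection{The general setup}
Let $G\acts V$ be a real finite dimensional orthogonal representation of a compact Lie group
with Lie algebra $\fg$. Fix a minimal system $\si=(\si_1,\dots,\si_n)$ of homogeneous generators
of $\R[V]^G$, and put $d_i=\deg\si_i$ and $d=\max_i d_i$. The fibers of $\si$ are the orbits.
Let $I$ be an open interval. We write $C^N(I,\si(V))$ for the $C^N$-curves $c:I\to\R^n$ with
values in $\si(V)$. A \emph{lift} of $c$ is a curve $\overline c:I\to V$ with
$\si\circ\overline c=c$.

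The isotropy group $G_v$ of $v\in V$ acts on $N_v=(\fg v)^\perp$. This is the
\emph{slice representation} at $v$. For $v=0$ it is $G\acts V$ itself.

\begin{definition*}
The representation $G\acts V$ is \emph{slice-connected} if, for every $v\in V$, all orbits of
$G_v\acts N_v$ are connected.
\end{definition*}

This holds if all isotropy groups are connected, for instance for the adjoint representation
of a connected group. It fails for every nontrivial action of a finite group.

\subsection{The main results}
The lifting problem was posed in \cite{AKLM}, where smooth lifts were found for smooth curves
that are nowhere infinitely tangent to a lower stratum. For arbitrary curves, differentiable
lifts were obtained in \cite{KLMR2}. The best general result known to us is that of
Parusi\'nski and Rainer \cite[Theorems 1 and 2]{PR}: $C^{d-1,1}$-curves have locally Lipschitz
lifts, and $C^d$-curves have $C^1$-lifts. For finite groups, and hence for polar representations,
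$C^{2d}$-curves have twice differentiable lifts \cite{KLMR3}, \cite[Corollary 3]{PR}.
See \cite{Survey} for a survey.

Our first theorem determines when one can go beyond $C^1$, and shows that one then gets $C^\infty$.

\begin{theorem}\label{thm:main}
For a real finite dimensional orthogonal representation of a compact Lie group the following
are equivalent.
\begin{enumerate}
\item $G\acts V$ is slice-connected.
\item Every $c\in C^\infty(I,\si(V))$ has a lift in $C^\infty(I,V)$.
\item For every $k$ there is $N$ such that every $c\in C^N(I,\si(V))$ has a lift in $C^k(I,V)$.
\item There is a modulus of continuity $\omega$ such that every $c\in C^\infty(I,\si(V))$ has a
lift that is locally of class $C^{1,\omega}$.
\end{enumerate}
In {\rm(3)}, given intervals $I_0\Subset I_1\Subset I$, there is a lift on $I_0$ with
\begin{equation}\label{eq:bound}
\|\overline c\|_{C^k(\overline I_0)}\le
C(G\acts V,k,I_0,I_1)\,\max_i\|c_i\|_{C^N(\overline I_1)}^{1/d_i}.
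\end{equation}
\end{theorem}

Thus, if $G\acts V$ is not slice-connected, $C^2$-lifts need not exist. Second derivatives
nevertheless do, with no restriction on the group.

\begin{theorem}\label{thm:twice}
For every real finite dimensional orthogonal representation of a compact Lie group, every
$c\in C^{2d}(I,\si(V))$ has a twice differentiable lift.
\end{theorem}

The results of \cite{PR} and \cite{Bony} suggest that $N=kd$ should work in
Theorem~\ref{thm:main}(3). This is false.

\begin{proposition}\label{prop:kd}
The scalar action $\on{U}(1)\acts\C^2$ is slice-connected and has $d=2$, but there is a
$C^8$-curve in its orbit space that has no $C^{3,1}$-lift.
\end{proposition}

We do not determine the least admissible $N$, and our proof gives no explicit value.

\begin{corollary}\label{cor:examples}\hfill
\begin{enumerate}
\item Every nonnegative $f\in C^\infty(I)$ equals $g^2+h^2$ for some real $g,h\in C^\infty(I)$.
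\item Every $C^\infty$-curve of hyperbolic polynomials of degree $m$ is the characteristic
polynomial of a $C^\infty$-curve of real symmetric $m\times m$ matrices. Its roots have a
parameterization of class $C^1\cap W^{2,1}_{\on{loc}}$.
\item Every $C^\infty$-curve of positive semidefinite Hermitian $m\times m$ matrices of rank
at most $r$ equals $A^*A$ for a $C^\infty$-curve $A$ of complex $r\times m$ matrices.
\end{enumerate}
\end{corollary}

\begin{proof}
For (3) let $\on{U}(r)$ act on $r\times m$ matrices by left multiplication. The entries of $A^*A$
generate the invariants, and the isotropy groups are unitary groups, hence connected.
Part (1) is the case $r=m=1$.

For (2) let $\on{O}(m)$ act on $\on{Sym}(m)$ by conjugation. The slice representations are
products of representations $\on{O}(m_i)\acts\on{Sym}(m_i)$. Their orbits are connected because
every symmetric matrix commutes with a reflection. Finally, the eigenvalues of a $C^{1,1}$-curve
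of Hermitian matrices can be chosen in $C^1\cap W^{2,1}_{\on{loc}}$, by \cite{Rainer}.
\end{proof}

Unpublished examples of nonnegative smooth functions that are not sums of squares of smooth
functions have been attributed to Cohen and Epstein. By (1) there are none in one variable.
They do exist in four or more variables \cite{BBCP}.

\subsection{Outline of the proof}
In Section~\ref{sec:hol} we lift holomorphic curves, with a bound on the lift. The bound comes from
factorization in the loop group and the maximum principle. This generalizes the Fej\'er--Riesz
theorem, whose matrix version was applied to determinantal representations in \cite{GKVW};
compare also \cite{Donaldson}. In Section~\ref{sec:approx} we adapt Artin's argument \cite{Artin}
to approximate smooth curves in $\si(V)$ by analytic ones. Together these give approximate
lifts on short intervals, to any order. In Section~\ref{sec:proof} we align and patch them, and an
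iteration of Nash--Moser type converges to an exact lift. Section~\ref{sec:counter} contains
the counterexamples and Section~\ref{sec:twice} the proof of Theorem~\ref{thm:twice}.
As in \cite{AKLM} and \cite{PR}, we often argue by induction over slice representations.
Bony's theorem is not used.

\begin{convention*}
The letter $C$ denotes constants that may change from line to line. We freely replace a group by
its image in a representation. A compact group is \emph{smaller} than another if it has
lower dimension, or equal dimension and fewer components. The identity component of $H$ is $H^0$.
\end{convention*}

\section{Reduction to slice representations}\label{sec:slice}

\subsection{Notation}
Put $\la\cdot y=(\la^{d_i}y_i)_i$, so that $\si(\la v)=\la\cdot\si(v)$, and let
$[y]=\max_i|y_i|^{1/d_i}$. The distance between orbits is $\dist_G(v,w)=\min_{g}\|gv-w\|$.
We allow either argument to be replaced by its image under $\si$. By \L ojasiewicz's inequality
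there is $\theta>0$ such that, on bounded sets,
\begin{equation}\label{eq:Loj}
\dist_G(v,w)\le C\|\si(v)-\si(w)\|^\theta .
\end{equation}
The \emph{speed} of a curve $c$ in $\si(V)$ is
$s_c(t)=\limsup_{t'\to t}\dist_G(c(t'),c(t))/|t'-t|$. A differentiable lift $\phi$ satisfies
$\|\phi'\|\ge s_c$.

The component of a lift in the fixed space $V^G$ is determined by the linear invariants. So we may
split off $V^G$ whenever convenient. If $V^G=0$, then $G_v$ is smaller than $G$ for all $v\ne0$.

\subsection{The slice theorem}
We recall some standard facts; see \cite{Schwarz} and \cite[Section 2]{PR}. Let $H=G_v$, with Lie
algebra $\mathfrak h$, and let $\mathfrak h^\perp\subseteq\fg$ be an invariant complement. The map
\begin{equation}\label{eq:chart}
\mathfrak h^\perp\times N_v\ni(\xi,x)\mapsto e^{\xi}(v+x)
\end{equation}
is an analytic chart near $v$. For small $x,y\in N_v$, the points $v+x$ and $v+y$ lie on the same
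$G$-orbit if and only if $y\in Hx$. Moreover $G_{v+x}=H_x$, and the slice representation of $G$ at
$v+x$ is isomorphic to that of $H$ at $x$. There are finitely many slice representations up to
isomorphism. The $x$-component of the inverse of \eqref{eq:chart} is $2$-Lipschitz near $v$, so
\begin{equation}\label{eq:dist}
\dist_H(x,y)\le2\dist_G(v+x,v+y)\quad\text{for small }x,y\in N_v.
\end{equation}

Let $\tau$ be a minimal system of generators of $\R[N_v]^H$. Its degrees $e_i$ are at most $d$
\cite[Lemma 3]{PR}. There are a polynomial map $\pi$ and an analytic germ $\varphi$ with
\begin{equation}\label{eq:red}
\si(v+x)=\pi(\tau(x))\ \text{ for all }x,\qquad \tau(x)=\varphi(\si(v+x))\ \text{ for small }x.
\end{equation}
For a curve $c$ near $\si(v)$ we call $c^*=\varphi\circ c$ its \emph{reduction at $v$}. If $x$
lifts $c^*$, then $v+x$ lifts $c$.

Suppose that $G\acts V$ is slice-connected. Then $H$ and $H^0$ have the same orbits in $N_v$, hence
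the same invariants. By the facts above, $H^0\acts N_v$ is again slice-connected. Taking $v=0$, we
see that $G$ may then be assumed connected.

\subsection{Gluing}
The following lemma is a variant of \cite[Subsection 5.3]{PR}.

\begin{lemma}\label{lem:glue}
Let $\phi_1,\phi_2$ be lifts of $c$ on an open interval, both $C^k$ with $1\le k\le\infty$, or both
twice differentiable. Then there are $g\in G$ and a lift $\phi$ of the same regularity that equals
$\phi_1$ near the left end and $g\phi_2$ near the right end. If $\|\phi_i'\|\le Cs_c$ for $i=1,2$,
we can achieve $\|\phi'\|\le C's_c$, where $C'$ depends only on $C$.
\end{lemma}

\begin{proof}
The orbit type is constant near a point where the isotropy group is smallest. Take $t_1$ in
such a neighborhood, and multiply $\phi_2$ by an element of $G$ so that $\phi_1(t_1)=\phi_2(t_1)=v$.
In the chart \eqref{eq:chart} we have $\phi_i=e^{\xi_i}(v+x_i)$ with $x_i$ fixed by $G_v$. Hence
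$x_1=x_2=:x$. Put
\[
\phi=e^{(1-\chi)\xi_1+\chi\xi_2}(v+x),\qquad \chi(t)=\chi_0((t-t_1)/\de),
\]
where $\chi_0$ is a fixed smooth function rising from $0$ to $1$ on $[-1,1]$ and $\de$ is small.

Now assume $\|\phi_i'\|\le Cs_c$. If $\phi_1'$ vanishes on the whole neighborhood, then all three
lifts are constant there. Otherwise choose $t_1$ with $\phi_1'(t_1)\ne0$. On $|t-t_1|\le\de$ we have
\[
\phi'=\phi_1'(t_1)+\big(\chi+(t-t_1)\chi'\big)\big(\phi_2'(t_1)-\phi_1'(t_1)\big)+o(1)
\qquad(\de\to0).
\]
Since $\|\phi_2'(t_1)\|\le C\|\phi_1'(t_1)\|$, this is bounded by a constant times $\|\phi_1'\|$.
\end{proof}

Consequently local lifts yield a global one, with the same type of speed bound. It suffices to apply
the lemma along a locally finite cover by intervals in which only consecutive ones overlap.

\section{Holomorphic lifts}\label{sec:hol}

\subsection{The complex quotient}
Let $G$ act unitarily on a complex vector space $U$; usually $U=V_\C$. Let
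$\si:U\to X=U\cq G_\C\subseteq\C^n$ be given by homogeneous generators. We use the following results
of Kempf and Ness \cite{KN} and Luna \cite{Luna}.
\begin{enumerate}
\item[(F1)] Each fiber of $\si$ contains exactly one closed $G_\C$-orbit. The vectors of least norm
in the fiber, called \emph{minimal}, form one $G$-orbit inside it. A vector $v$ is minimal if and
only if $v\perp\fg v$ for the Hermitian product. By homogeneity, minimal vectors satisfy
$\|v\|\le C_0[\si(v)]$.
\item[(F2)] The function $g\mapsto\|gv\|^2$ is geodesically convex on $G\backslash G_\C$.
\item[(F3)] If $v$ is minimal, $H=G_v$, and $N=(\fg_\C v)^\perp$, then $x\mapsto v+x$ induces a local
biholomorphism from $(N\cq H_\C,0)$ to $(X,\si(v))$.
\item[(F4)] $X$ is a finite disjoint union of smooth locally closed subvarieties $X_0$, the
\emph{strata}, such that the union $Y$ of the closed orbits over $X_0$ is Zariski closed in
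$\si^{-1}(X_0)$ and is a holomorphic fiber bundle over $X_0$.
\end{enumerate}

Let $U=V_\C$. Real vectors are minimal. If $v=a+ib$ is minimal, with $a,b\in V$, then $b\in N_a$
by (F1). Hence $G_v=G_a\cap G_b=G_{v'}$, where $v'=a+\ep b$ and $\ep>0$ is small. Both $N$ and
$(N_{v'})_\C$ are complements of $(\fg/\mathfrak h)_\C$ in the $H$-module $V_\C$. So:
\begin{enumerate}
\item[(F5)] For $U=V_\C$, the representation $H\acts N$ in (F3) is the complexification of a slice
representation of $G\acts V$.
\end{enumerate}

\subsection{From local lifts to bounded lifts}

\begin{proposition}\label{prop:global}
Let $G$ be connected and $U=V_\C$. Let $\Omega\subseteq\C$ be a bounded convex domain with smooth
boundary, and let $\ga$ be a holomorphic map from a neighborhood of $\overline\Omega$ to $X$, all of
whose germs have holomorphic lifts. Let $\Sigma\subseteq\partial\Omega\cap\R$ be empty, or a compact
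segment such that $\ga$ maps a real neighborhood of $\Sigma$ into $\si(V)$. Then $\ga$ has a lift
$\Phi$, continuous on $\overline\Omega$ and holomorphic on $\Omega$, with $\Phi(\Sigma)\subseteq V$ and
\[
\|\Phi\|\le M:=2C_0\max_{\overline\Omega}[\ga].
\]
\end{proposition}

\begin{proof}
Assume $M>0$. Choose a convex open set $\Omega'\supseteq\overline\Omega$, a finite set
$Z\subseteq\overline\Omega$, and a stratum $X_0$ with $\ga(\Omega'\setminus Z)\subseteq X_0$. Let $Y$
be as in (F4), with Zariski closure $\overline Y$.

\emph{Step 1: the germs of $\ga$ have lifts in $\overline Y$.}
Let $\mathcal O$ be the ring of holomorphic germs at the given point, $F$ its field of fractions,
and $\Psi\in V_\C(\mathcal O)$ a lift. Over the algebraic closure of $F$, the orbit closure of $\Psi$
meets $\overline Y$. Since $F$ is perfect, Kempf's theorem \cite[Section 4]{Kempf} gives a
one-parameter subgroup $\la$ of $G_\C$, defined over $F$, with
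$\lim_{s\to0}\la(s)\Psi\in\overline Y$. Write $\la=b\la_0b^{-1}$, where $\la_0$ is defined over $\C$
and $b\in G_\C(F)$. Let $P$ be the parabolic subgroup of $\la_0$. As $G_\C/P$ is projective, $b=b_0p$
with $b_0\in G_\C(\mathcal O)$ and $p\in P(F)$. Then
\[
\lim_{s\to0}\la_0(s)b_0^{-1}\Psi
=\Big(\lim_{s\to0}\la_0(s)p\la_0(s)^{-1}\Big)\lim_{s\to0}\la_0(s)b^{-1}\Psi
\]
exists, lies in $\overline Y$, and lifts $\ga$. It is the component of $b_0^{-1}\Psi$ of
$\la_0$-weight zero, so it is holomorphic.

\emph{Step 2: a smooth lift.}
Near $\Sigma$ there is a real analytic lift in $V$ \cite[Theorem 4]{PR}. Extend it holomorphically to
a thin closed disc around $\Sigma$. By (F1) and the identity theorem it has values in $\overline Y$.
On small disjoint discs around the points of $Z\setminus\Sigma$ take the lifts of Step~1. Off $Z$ all
these lifts are sections of the bundle $\ga^*Y$, whose fibers are connected. Join the discs by
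disjoint arcs to form a contractible set $\Gamma$, and extend the section over the arcs. Since
$\Omega'\setminus Z$ deformation retracts onto $\Gamma\setminus Z$, the section extends to
$\Omega'\setminus Z$. After smoothing we have a $C^\infty$-lift $\phi$ on $\Omega'$ that is
holomorphic near $Z$, real on $\Sigma$, and in $Y$ off $Z$.

\emph{Step 3: a holomorphic lift.}
Since $\si\circ\phi$ is holomorphic, $\partial_{\bar z}\phi$ is tangent to the $G_\C$-orbit of $\phi$
off $Z$. There the orbits have constant dimension. So the solution $A:\Omega'\to\fg_\C$ of
$\partial_{\bar z}\phi+A\phi=0$ of least norm is smooth, and it vanishes near $Z$. The equation
$\partial_{\bar z}h=hA$ has local $G_\C$-valued solutions \cite{KM}. They define a holomorphic
principal bundle on $\Omega'$, which is trivial \cite{Grauert}. Hence there is a global solution $h$,
and $h\phi$ is a holomorphic lift.

\emph{Step 4: the boundary values.}
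The set $\{g\in G_\C:\|g\phi(z)\|<M\}$ is nonempty for $z\in\partial\Omega$, by (F1). It is
connected, by (F2), and it contains $1$ if $z\in\Sigma$. The defining condition is open in $(z,g)$.
Therefore there is a smooth loop $\beta:\partial\Omega\to G_\C$ with $\|\beta\phi\|<M$ and $\beta=1$
on $\Sigma$.

By the Iwasawa decomposition of the loop group \cite[Theorem 8.1.1 and Section 8.6]{PS}, transported
by a Riemann map, $\beta h^{-1}=uf$ on $\partial\Omega$. Here $u:\partial\Omega\to G$ is smooth, and
$f:\overline\Omega\to G_\C$ is smooth and holomorphic on $\Omega$. The lift $\Phi=fh\phi$ equals
$u^{-1}\beta\phi$ on $\partial\Omega$. So it is real on $\Sigma$, and $\|\Phi\|\le M$ by the maximum
principle.
\end{proof}

\subsection{Lifting germs}
By a \emph{Puiseux arc} we mean a convergent Puiseux series in $z$ with nonnegative exponents. We
write $f^\sharp(z)=f(e^{2\pi i}z)$. The next lemma adds equivariance to the ramified lifts of
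\cite{LMR}. For $\vartheta=1$ it is a form of the root stack valuative criterion of \cite{BIS}.

\begin{lemma}\label{lem:twist}
Let $G\subseteq\on{U}(U)$ be compact, and let $\vartheta\in\on{U}(U)$ normalize $G$. Every Puiseux arc
$\ga$ in $U\cq G_\C$ with $\ga^\sharp=\vartheta\ga$ lifts to a Puiseux arc $v$ in $U$ such that
$v^\sharp=g\vartheta v$ for some $g\in G$.
\end{lemma}

\begin{proof}
We use induction on the size of $G$. We may assume $U^G=0$ and $\ga\not\equiv0$. Let
$a=\min_i\on{ord}(\ga_i)/d_i$ and $\tilde\ga=z^{-a}\cdot\ga$. Then $\tilde\ga(0)\ne0$ and
$\tilde\ga^\sharp=e^{-2\pi ia}\vartheta\tilde\ga$. Let $v_0$ be minimal over $\tilde\ga(0)$. So is
$e^{-2\pi ia}\vartheta v_0$. Hence there is $g_0\in G$ such that
$\vartheta'=e^{-2\pi ia}g_0\vartheta$ fixes $v_0$.

This map normalizes $H=G_{v_0}$, preserves the slice $N$, and commutes with the biholomorphism in
(F3). By induction, $\tilde\ga$ has a lift $v_0+x$ with $x^\sharp=h\vartheta'x$ for some $h\in H$.
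Then $v=z^a(v_0+x)$ lifts $\ga$, and $v^\sharp=hg_0\vartheta v$.
\end{proof}

\begin{proposition}\label{prop:germ}
If $G\acts V$ is slice-connected, every holomorphic germ $\ga:(\C,0)\to V_\C\cq G_\C$ has a
holomorphic lift.
\end{proposition}

\begin{proof}
We may assume that $G$ is connected and $V^G=0\ne V$, and we use induction on $\dim G$. If
$\ga(0)\ne0$, then (F3) and (F5) reduce the problem to $H^0\acts N_{v'}$ for a real slice
representation $H\acts N_{v'}$ with $\dim H<\dim G$. So such germs lift.

In general, Lemma~\ref{lem:twist} gives a lift $v$ with $v^\sharp=gv$. We claim that $g$ can be
arranged to have the eigenvalue $1$. Suppose it does not. Take a maximal torus $T\ni g$ and decompose
$v$ into weight components:
\[
v=\sum_\mu z^{a_\mu}w_\mu(z),\qquad e^{2\pi ia_\mu}=\mu(g),\quad 0<a_\mu<1,\quad
w_\mu\text{ holomorphic}.
\]
Here $\mu$ runs over all weights of $V_\C$. Let $\la$ be a cocharacter of $T$ acting nontrivially,
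with integer weights $n_\mu$. Since $V$ is real, some $n_\mu$ is negative. Let $s>0$ be the least
number with $a_\mu+sn_\mu=0$ for some $\mu$. Replace $v$ by
$\la(z^s)v=\sum z^{a_\mu+sn_\mu}w_\mu$, and $g$ by $\la(e^{2\pi is})g$. The new lift still has
nonnegative exponents, and the claim follows.

Let $v_1\in V$ be a nonzero vector fixed by $g$. Then $\ga_\ep=\si(v+\ep v_1)$ is single valued and
bounded. So it is holomorphic near a fixed closed disc $\overline\Omega$ around $0$, and it converges
to $\ga$ uniformly as $\ep\to0$. The complex bilinear extension of the inner product is invariant,
and its value on $(v(0)+\ep v_1,v(0)+\ep v_1)$ is a nonzero polynomial in $\ep$. Thus
$\ga_\ep(0)\ne0$ for small $\ep\ne0$, and the germ of $\ga_\ep$ at $0$ lifts. At any other point a
branch of $v+\ep v_1$ is a lift. By Proposition~\ref{prop:global} the $\ga_\ep$ have uniformly bounded
lifts on $\Omega$. By Montel's theorem a subsequence converges to a lift of $\ga$.
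\end{proof}

\begin{corollary}\label{cor:hol}
Let $G\acts V$ be slice-connected. Let $\ga:\{|z|<2\}\to\C^n$ be holomorphic and bounded, with
$\ga((-2,2))\subseteq\si(V)$. Then $\ga$ has a holomorphic lift $\Phi$ on $\{|z|<1/2\}$ that maps real
points to $V$ and satisfies $\|\Phi\|\le2C_0\sup[\ga]$.
\end{corollary}

\begin{proof}
By the identity theorem $\ga$ has values in $X$. Take $\Sigma=[-1/2,1/2]$ and a suitable $\Omega$ in
the upper half plane containing the upper half of $\{|z|<1/2\}$. Apply Propositions~\ref{prop:germ}
and \ref{prop:global}, and then Schwarz reflection.
\end{proof}

\section{Approximation by analytic curves}\label{sec:approx}

The Taylor polynomials of a curve in $\si(V)$ need not have values in $\si(V)$. We correct them by the
method of \cite{Artin}. The set $\si(V)$ is \emph{basic closed}, that is, defined by finitely many
simultaneous polynomial inequalities $q\ge0$ \cite{PrS}. Below, $\|c\|_{C^N}$ is the supremum of the
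norms of the derivatives of order at most $N$.

\begin{proposition}\label{prop:approx}
Let $S\subseteq\R^n$ be basic closed and $K\ge1$. There are $N$ and $\rho_0>0$ with the following
property. If $c\in C^N([-1,1],S)$, $\|c\|_{C^N}\le1$, and $0<\rho\le\rho_0$, then there is a
holomorphic $\ga:\{|z|<2\}\to\C^n$ with $\|\ga\|\le3$, $\ga((-2,2))\subseteq S$, and
$\|\ga(x)-c(\rho x)\|\le\rho^K$ for $x\in[-1,1]$.
\end{proposition}

\begin{proof}
Otherwise there are counterexamples $(c_\nu,\rho_\nu)$ with $\|c_\nu\|_{C^\nu}\le1$ and
$\rho_\nu\to0$. We mostly omit the index $\nu$. Call a sequence \emph{negligible} if it is $O(\rho^M)$
for every $M$. Let $T$ be the Taylor polynomial of $c$ at $0$ of degree $\nu-1$, and put
$u(z)=T(\rho z)$. Then $\|u\|\le e$ on $|z|\le1/\rho$, and $u(x)-c(\rho x)$ is negligible on bounded
real intervals.

\emph{Step 1: a prime ideal.}
For $f\in\R[y_1,\dots,y_n]$, the $j$th Taylor coefficient of $f(u)$ is at most $C_f\rho^j$. Let
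$|f|_\nu$ be the largest modulus of these coefficients. It is negligible if and only if $f(u)$ is
negligible on every fixed disc. The polynomials $f$ with this property form a proper ideal $\fp$, which
can only grow on passing to a subsequence. By Noetherianity we may assume that it does not grow.

For $f\notin\fp$ we then have $|f|_\nu\ge\rho^M$ for some $M$ and all large $\nu$. So along a
subsequence $f(u)/|f|_\nu$ converges locally uniformly to a nonzero polynomial. In particular $\fp$ is
prime. Let $r$ be its height. By the Jacobian criterion there are $f=(f_1,\dots,f_r)$ in $\fp$, an
$r\times r$ minor $q_1\notin\fp$ of the Jacobian matrix of $f$, and $q_2\notin\fp$ with
$q_2\fp\subseteq(f_1,\dots,f_r)$. (If $r=0$, take $q_1=q_2=1$.) Let $q_3,\dots,q_s$ be those of the
polynomials defining $S$ that are not in $\fp$.

\emph{Step 2: preparation.}
Pass to a subsequence along which all $q_l(u)/|q_l|_\nu$ converge. Choose $R\ge2$ so that the zeros of
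the limits lie in $|z|<R/2$, and let $D=\{|z|\le R\}$. By Hurwitz's theorem,
\[
q_l(u)=\la_lW_lU_l\quad\text{on }D .
\]
Here $W_l$ is a real monic polynomial of fixed degree with zeros in $|z|<R/2$, $U_l\to1$ uniformly, and
$\la_l\in\R$ satisfies $|\la_l|\ge\rho^M$ for some $M$. Let $l\ge3$. Since $q_l(c)\ge0$, evaluation at
$R$ shows that $\la_l>0$. Hence the negative part of $W_l$ on $[-R,R]$ is negligible.

Put $W=\prod_lW_l$ and divide: $u=W^2Q+E$ with $\deg E<2\deg W$. Both $Q$ and $E$ are bounded on $D$.
Consider the conditions
\begin{equation}\label{eq:system}
W_l\mid q_l(E)\ \ (l\ge1),\qquad W^2\mid f_i(E)\ \ (i\le r),\qquad
W_l\ge0\text{ on }[-R,R]\ \ (l\ge3).
\end{equation}
They define a closed semialgebraic set in the space of coefficients of $(W_1,\dots,W_s,E)$, whose
dimension does not depend on $\nu$. Our bounded sequence satisfies them up to negligible errors: the
remainders of the divisions and the negative parts of the $W_l$ are negligible. By \L ojasiewicz's
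inequality there is an exact real solution $(\tilde W_1,\dots,\tilde W_s,\tilde E)$ at negligible
distance.

Put $\tilde W=\prod_l\tilde W_l$ and $\tilde u=\tilde W^2Q+\tilde E$. Then $\tilde u-u$ is negligible on
$D$. By \eqref{eq:system} and the maximum principle,
\[
f(\tilde u)=\tilde W^2a,\qquad q_l(\tilde u)=\la_l\tilde W_l\tilde U_l ,
\]
where $a$ and $\tilde U_l-U_l$ are holomorphic and negligible on $D$.

\emph{Step 3: correction.}
We look for $\ga=\tilde u+\tilde Wy$, where $y$ has nonzero components only in the $r$ variables of the
minor $q_1$. Let $J$ be the corresponding square block of the Jacobian matrix at $\tilde u$. Then
\[
f(\ga)=\tilde W^2a+\tilde WJy+\tilde W^2\mathcal Q(y),
\]
where $\mathcal Q$ is a polynomial in $y$ with bounded coefficients and no terms of degree below $2$. So
$f(\ga)=0$ provided that
\[
y=-\frac{\tilde W}{q_1(\tilde u)}\,\on{adj}(J)\,\big(a+\mathcal Q(y)\big).
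\]
The factor $\tilde W/q_1(\tilde u)$ is holomorphic and $O(\rho^{-M})$ on $D$. The contraction principle,
in the Banach algebra of functions continuous on $D$, holomorphic inside, and real on $[-R,R]$, gives a
negligible solution $y$.

We still have $q_l(\ga)=\la_l\tilde W_l(1+o(1))$. Thus $q_2(\ga)\not\equiv0$, and so all of $\fp$
vanishes on $\ga$. Also $q_l(\ga)\ge0$ on $[-R,R]$ for $l\ge3$. Hence $\ga([-R,R])\subseteq S$. Since
$\ga-u$ is negligible, $(c_\nu,\rho_\nu)$ is not a counterexample for large $\nu$.
\end{proof}

Let $\cK(N,B)$ be the set of $c\in C^N(\R,\si(V))$ such that $\|c\|_{C^N}\le B$ and all vectors over
$c(\R)$ have norm at most $1/2$.

\begin{corollary}\label{cor:local}
Let $G\acts V$ be slice-connected and $K\ge1$. There are $N$ and $M$, and for every $B$ there is
$\rho_0>0$, with the following property. For $c\in\cK(N,B)$, $\rho\le\rho_0$, and $t_0\in\R$ there is a
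$V$-valued polynomial $P$ of degree at most $M$ with
\[
\dist_G(P(t),c(t))\le\rho^K\quad\text{for }|t-t_0|\le\rho .
\]
\end{corollary}

\begin{proof}
We may assume $B\ge1$ and $t_0=0$. Apply Proposition~\ref{prop:approx} to $B^{-1}\cdot c$, with radius
$\rho^{1/2}$ and with an exponent so large that, by \eqref{eq:Loj}, the error in $\dist_G$ is
$O(\rho^{K+1})$. Lift $\ga$ by Corollary~\ref{cor:hol}. On $|z|\le\rho^{1/2}$ the lift differs by
$O(\rho^{K+1})$ from its Taylor polynomial $P_0$ of degree $2K+1$. Take $P(t)=BP_0(\rho^{-1/2}t)$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}: existence of lifts}\label{sec:proof}

In this section $G$ is connected and $G\acts V$ is slice-connected. We prove that (1) implies (2) and (3).

\subsection{Definable families}
\emph{Definable} means definable in the o-minimal structure $\R_{\on{an}}$ of globally subanalytic sets
\cite{DM}. The exponential map of $G$ is definable on each ball. We use definable choice, cell
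decomposition, and polynomial boundedness. The last of these says that a positive definable function of
$\ep$ exceeds some power of $\ep$ as $\ep\to0^+$.

\begin{lemma}\label{lem:def}
Let $(f_a)$ be a uniformly bounded definable family of vector valued functions on $[0,1]$, and let
$m\ge1$. There is $C$ such that each $f_a$ is $C^m$ off a set $Z_a\supseteq\{0,1\}$ of at most $C$ points,
and $\|f_a^{(j)}(s)\|\le C\dist(s,Z_a)^{-j}$ for $j\le m$.
\end{lemma}

\begin{proof}
Choose $Z_a$ so that, on each complementary interval, $f_a$ is $C^m$ and all components of its derivatives
of order at most $m$ are monotone. A monotone derivative at $s$ lies between the left and the right
difference quotients with step $\dist(s,Z_a)/2$. Now use induction on $j$.
\end{proof}

\subsection{Patching approximate lifts}
First we join nearby points of an orbit without moving far.

\begin{lemma}\label{lem:connect}
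There are $l$ and $C$ such that for all $v\in V$ and $w\in Gv$ there are $\xi_1,\dots,\xi_l\in\fg$ of norm
at most $C$ with $w=e^{\xi_l}\cdots e^{\xi_1}v$ and
\[
\|e^{u\xi_i}e^{\xi_{i-1}}\cdots e^{\xi_1}v-v\|\le C\|v-w\|\qquad(0\le u\le1,\ 1\le i\le l).
\]
\end{lemma}

\begin{proof}
We use induction on $\dim G$, and may assume $V^G=0$ and $\|v\|=1$. Cover the unit sphere by finitely many
bi-Lipschitz charts \eqref{eq:chart}. If $\|v-w\|$ is at least a Lebesgue number of the cover, one factor
suffices, because the exponential map sends some ball onto $G$.

Otherwise $v=e^a(v_0+x)$ and $w=e^b(v_0+y)$ in one chart, with $\|a-b\|+\|x-y\|\le C\|v-w\|$. We have
$y\in Hx=H^0x$, where $H=G_{v_0}$. Join $x$ to $y$ by the induction hypothesis for $H^0\acts N_{v_0}$, and
conjugate the factors by $e^a$. This joins $v$ to $e^a(v_0+y)$. Finish with the factor $e^be^{-a}$, whose
logarithm is $O(\|v-w\|)$.
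\end{proof}

\begin{lemma}\label{lem:patch}
Fix $M,m,p\ge1$. Let $r:\R\to(0,1]$ be $1$-Lipschitz with $\inf r>0$, let $\eta\le1/2$, and let
$c:\R\to\si(\{\|v\|\le1/2\})$. Suppose that for each $s$ there is a polynomial $P_s$ of degree at most $M$
with $\dist_G(P_s,c)\le\eta$ on $B_s=[s-r(s)/2,s+r(s)/2]$. Then there is $\psi\in C^m(\R,V)$ with
\[
\dist_G(\psi,c)\le3\eta,\qquad\|\psi^{(j)}\|\le Cr^{-j}\quad(j\le m).
\]
If moreover $\|P_s-\phi\|\le Ar(s)^p$ on each $B_s$ for some curve $\phi$, then $\|\psi-\phi\|\le CAr^p$.
The constant $C$ depends only on $G\acts V$, $M$, $m$, and $p$.
\end{lemma}

\begin{proof}
Choose $(s_n)_{n\in\Z}$ with $s_{n+1}=s_n+r(s_n)/4$. The interval $[s_n,s_{n+1}]$ lies in
$B_{s_n}\cap B_{s_{n+1}}$, and on it $r$ is comparable to its length. It suffices to pass from $P=P_{s_n}$
to $Q=P_{s_{n+1}}$ inside this interval. Rescale it to $[0,1]$. Then $P$ and $Q$ are bounded by $1$.

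Choose, definably in $(P,Q,s)$, a point $w(s)\in GP(s)$ nearest to $Q(s)$, and elements $\xi_i(s)$ as in
Lemma~\ref{lem:connect} for the pair $(P(s),w(s))$. Then $\|Q-w\|\le\min\{2\eta,\|Q-P\|\}$. By
Lemma~\ref{lem:def} there is a subinterval of length at least $1/C$ on which $w$ and the $\xi_i$ have
$C^m$-norm at most $C$. Take smooth functions $\chi_1,\dots,\chi_l$, with derivatives bounded by $C$, that
rise from $0$ to $1$ one after the other inside this subinterval. Put
\[
\psi=e^{\chi_l\xi_l}\cdots e^{\chi_1\xi_1}P+\chi_l\,(Q-w).
\]
This curve equals $P$ on the left and $Q$ on the right. It has $C^m$-norm at most $C$, and it satisfies
$\dist_G(\psi,c)\le3\eta$ and $\|\psi-P\|\le C\|Q-P\|$.
\end{proof}

\subsection{Aligning two curves near a point}
The next lemma is a finite order version of \cite[Lemma 3.8]{AKLM}. It holds for every compact group.

\begin{lemma}\label{lem:jet}
Let $P,Q$ be analytic germs $(\R,0)\to V$ with $\dist_G(P,Q)=O(|s|^p)$, where $p\ge0$ is an integer. Then
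$gQ-P=O(|s|^p)$ for some analytic germ $g:(\R,0)\to G$.
\end{lemma}

\begin{proof}
We use induction on the size of $G$, and then on $p$. We may assume $p\ge1$, $V^G=0$, and $P(0)=Q(0)=v$. If
$v=0$, divide both germs by $s$. Otherwise write $P=e^a(v+x)$ and $Q=e^b(v+y)$ in the chart
\eqref{eq:chart}. By \eqref{eq:dist} and induction, $hy-x=O(|s|^p)$ for an analytic germ $h$ in $G_v$. Take
$g=e^ahe^{-b}$.
\end{proof}

\begin{lemma}\label{lem:align}
For each $p\ge1$ there is an integer $\ell\ge1$ such that the following holds for all small $\ep>0$. Let
$P,Q$ be $V$-valued polynomials of degree at most $p$, with coefficients of norm at most $1$, such that
\[
\dist_G(P(s),Q(s))\le\ep^\ell+|s|^{p+1}\qquad(|s|\le1).
\]
Then there are $\de\in[\ep^\ell,\ep]$, $g_0\in G$, and a $\fg$-valued polynomial $\xi$ of degree at most $p$,
with coefficients of norm at most $1$, such that
\[
\|g_0e^{\xi(s/\de)}Q(s)-P(s)\|\le\de^p\qquad(|s|\le\de).
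\]
\end{lemma}

\begin{proof}
Let $E(\ep)$ be the set of $\eta\in(0,\ep]$ for which the assertion holds with $\eta$ replacing $\ep^\ell$
in both places. It is definable, and with $\eta$ it contains all smaller positive numbers. By polynomial
boundedness it is enough to show that $E(\ep)\ne\emptyset$.

Suppose it is empty. Then a sequence of counterexamples with $\eta\to0$ converges to a pair with
$\dist_G(P,Q)\le|s|^{p+1}$. By Lemma~\ref{lem:jet}, $g_0e^{\zeta(s)}Q-P=O(|s|^{p+1})$ for some $g_0$ and some
polynomial $\zeta$ of degree at most $p$ with $\zeta(0)=0$. Fix $\de\le\ep$ so small that
$\xi(s)=\zeta(\de s)$ has coefficients of norm at most $1$ and the error on $|s|\le\de$ is at most
$\de^p/2$. The same $\de$, $g_0$, $\xi$ work for all nearby pairs. This is a contradiction.
\end{proof}

\subsection{The inductive step}

\begin{definition*}
A \emph{$(\rho,q)$-lift} of $c$ is a curve $\phi\in C^q(\R,V)$ with $\dist_G(\phi,c)\le\rho^q$ and
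$\|\phi^{(j)}\|\le\rho^{-j}$ for $1\le j\le q$.
\end{definition*}

Such lifts exist for $c\in\cK(N,B)$ whenever $N\ge N(q)$ and $\rho\le\rho_0(q,B)$. To see this, apply
Corollary~\ref{cor:local} with radius $\rho^{1/2}$ and $K=2q+2$, and then Lemma~\ref{lem:patch} with
$r\equiv\rho^{1/2}$. The essential point in the next proposition is that $q$ and $L$ do not depend on $q'$.

\begin{proposition}\label{prop:step}
For each $k\ge1$ there are integers $q=q(k)\ge k$ and $L=L(k)\ge2$ with the following property. For every
$q'\ge q$ there is $N$, and for every $B$ there is $\rho_0\in(0,1/2)$, such that if $c\in\cK(N,B)$,
$\rho\le\rho_0$, and $\phi$ is a $(\rho,q)$-lift of $c$, then $c$ has a $(\rho^L,q')$-lift $\psi$ with
$\|\psi-\phi\|_{C^k}\le\rho$.
\end{proposition}

\begin{proof}
Let $p=8k+4$, take $\ell$ from Lemma~\ref{lem:align}, and put
\[
q=\ell p+1,\qquad L=\ell+4,\qquad m=Lq'+1 .
\]
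Take $N$ from Corollary~\ref{cor:local} for $K=m$. Constants may depend on $k$, $q'$, and $B$, and $\rho$ is
small in terms of them. We work in the variable $s=t/\rho^2$, so that $\|\partial_s^j\phi\|\le\rho^j$ for
$1\le j\le q$.

For $n\in\Z$, Corollary~\ref{cor:local} gives a polynomial $Q_n$ of bounded degree with
$\dist_G(Q_n,c)\le\rho^m$ on $|s-n|\le1/\rho$. There $\|Q_n\|\le1$, and hence
$\|\partial_s^jQ_n\|\le C\rho^j$. We shall move $Q_n$ close to $\phi$ along the orbits in two ways.

\emph{Step 1: away from a discrete set.}
On $[n,n+1]$, the curve $\phi$ is within $\rho^q$ of its Taylor polynomial of degree $q-1$ at $n$. Choose a
point $w_n(s)\in GQ_n(s)$ nearest to the value of this polynomial, definably in $s$ and in the coefficients
of the two polynomials. By Lemma~\ref{lem:def} there is a set $Z\supseteq\Z$, with at most $C$ points in
each unit interval, such that on $[n,n+1]\setminus Z$
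\begin{equation}\label{eq:wn}
\|w_n-\phi\|\le4\rho^q,\qquad\|\partial_s^jw_n\|\le C\dist(s,Z)^{-j}\quad(j\le m).
\end{equation}

\emph{Step 2: near the discrete set.}
Let $z\in Z\cap[n,n+1)$. On $|s-z|\le1$, the curves $\phi$ and $Q_n$ differ from their Taylor polynomials of
degree $p$ at $z$ by at most $\frac12|s-z|^{p+1}$ each. Also $\dist_G(\phi,Q_n)\le2\rho^q\le\rho^\ell$.
Apply Lemma~\ref{lem:align} to these Taylor polynomials with $\ep=\rho$, and let the resulting curve in $G$
act on $Q_n$. We get $\de(z)\in[\rho^\ell,\rho]$ and a smooth curve $\tilde w_z(s)\in GQ_n(s)$ such that, on
$|s-z|\le\de(z)$,
\begin{equation}\label{eq:wz}
\|\tilde w_z-\phi\|\le C\de(z)^p,\qquad\|\partial_s^j\tilde w_z\|\le C\de(z)^{-j}\quad(j\le m).
\end{equation}
There are boundedly many points of $Z$ near $z$. So, after dividing $\de(z)$ by a bounded factor, we may
assume that no point of $Z$ has distance from $z$ in $[\de(z)/4,4\de(z)]$. Then \eqref{eq:wz} still holds,
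and $\de(z)\ge\rho^\ell/C$.

\emph{Step 3: a common scale.}
Define the $1$-Lipschitz function
\[
r(s)=\min\Big\{\rho,\ \max\Big\{\dist(s,Z),\ \max_{z\in Z}\big(\de(z)-|s-z|\big)\Big\}\Big\}.
\]
If $|s-z|\le\de(z)$, then $r(s)\ge\de(z)/4$. This is clear for $|s-z|\le\de(z)/2$, and otherwise
$\dist(s,Z)\ge\de(z)/4$ by the choice of $\de(z)$. It follows that $\rho^\ell/C\le r\le\rho$ everywhere.

We claim that on each interval $[s-r(s)/2,s+r(s)/2]$ there is a curve $w$ with
\[
\dist_G(w,c)\le\rho^m,\qquad\|w-\phi\|\le Cr(s)^p,\qquad\|\partial_s^jw\|\le Cr(s)^{-j}\quad(j\le m).
\]
If $r(s)\le\dist(s,Z)$, use \eqref{eq:wn} and $q>\ell p$. Otherwise $r(s)\le\de(z)-|s-z|$ for some $z$. Then
$\de(z)/4\le r(s)\le\de(z)$, and we use \eqref{eq:wz}.

\emph{Step 4: patching.}
Let $P_s$ be the Taylor polynomial of $w$ at $s$ of degree $m-1$. It is within $C\rho^m$ of $w$ on the
interval of radius $\rho r(s)/2$ around $s$. Lemma~\ref{lem:patch}, with the scale function $\rho r$, yields
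$\psi\in C^m(\R,V)$ with
\[
\dist_G(\psi,c)\le C\rho^m,\qquad\|\psi-\phi\|\le Cr^p,\qquad
\|\partial_s^j\psi\|\le C(\rho r)^{-j}\quad(j\le m).
\]
In the variable $t$ we have $\|\partial_t^j\psi\|\le C\rho^{-(\ell+3)j}$. So $\psi$ is a $(\rho^L,q')$-lift.

Finally, interpolate between the bounds for $\psi-\phi$ and for its derivative of order $2k$, on intervals
of length $\rho r(s)$. This gives $\|\partial_s^j(\psi-\phi)\|\le C(\rho r)^{-j}r^{p/2}$ for $j\le k$. Since
$r\le\rho$,
\[
\|\partial_t^j(\psi-\phi)\|\le C(\rho^3r)^{-k}r^{p/2}\le Cr^{p/2-4k}=Cr^2\le\rho .\qedhere
\]
\end{proof}

\subsection{End of proof}
Let $\chi$ be a cutoff function that equals $1$ on $I_0$ and is supported in $I_1$. Replace $c$ by
$(\chi/\la)\cdot c$, where $\la=C\max_i\|c_i\|^{1/d_i}_{C^N(\overline I_1)}$ and $C$ is large. (If $\la=0$
there is nothing to do.) This curve belongs to $\cK(N,1)$. In view of Lemma~\ref{lem:glue}, it suffices to
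lift such curves. In the $C^\infty$ case we do this with $N=0$, and the new curve has compact support.

For (3), fix $k$, take $q'=q=q(k)$, and let $N$ be large enough for Proposition~\ref{prop:step} and for the
existence of $(\rho,q)$-lifts. Start with a $(\rho,q)$-lift, for a small $\rho$ independent of $c$, and apply
Proposition~\ref{prop:step} repeatedly. The $j$th increment has $C^k$-norm at most $\rho^{L^{j-1}}$, and the
distance to $c$ tends to zero. The limit is a $C^k$-lift with norm bounded independently of $c$. This proves
(3) and \eqref{eq:bound}.

For (2), note that for every $N$ the curve $c$ lies in $\cK(N,B_N)$ for some $B_N$. Let $\rho_k$ be the
threshold in Proposition~\ref{prop:step} for $k$, for $q'_k=\max\{q(k),q(k+1)\}$, and for the corresponding
$B_N$. Start with a $(\rho,q(1))$-lift, where $\rho\le\rho_1$.

At stage $k$ we have a $(\rho,q(k))$-lift with $\rho\le\rho_k$. Apply Proposition~\ref{prop:step} with $k$
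and $q'_k$ at least once, and repeat until the current $\rho$ is at most $\rho_{k+1}$. The result is a
$(\rho,q(k+1))$-lift, so we can go on to stage $k+1$.

Each application at least squares $\rho$. From stage $k$ on, the iterates are of class $C^k$ and the
increments are summable in $C^k$. The limit is therefore a $C^\infty$-lift of $c$. \qed

\section{Curves without regular lifts}\label{sec:counter}

Both examples are assembled from bumps, as in \cite{BBCP}. We may assume $0\in I$. Let $\chi$ be smooth,
supported in $(-1/4,1/4)$, and equal to $1$ near $0$. Put $t_\nu=2^{-\nu}$. If the curves $\ga_\nu$ in an
orbit space are bounded in $C^N([-1,1])$, then
\begin{equation}\label{eq:bumps}
t\mapsto\sum_{\nu\ge1}\Big(2^{-\nu^2}\chi\big(2^\nu(t-t_\nu)\big)\Big)\cdot\ga_\nu(t-t_\nu)
\end{equation}
is a $C^N$-curve in the same orbit space. Indeed, the supports are disjoint and the $C^N$-norms of the terms
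decay faster than any power of $t_\nu$.

\subsection{End of the proof of Theorem~\ref{thm:main}}
Each of (2) and (3) implies (4). We show that (4) fails if (1) does. So let $H=G_v$, $h\in H$, and $x\in N_v$
satisfy $hx\notin H^0x$. We use the notation of \eqref{eq:red}.

Write $x=\sum_{0\le\alpha<1}x_\alpha$ in $(N_v)_\C$, where $hx_\alpha=e^{2\pi i\alpha}x_\alpha$. Put
\[
y(t)=x_0+\sum_{0<\alpha<1}(1+it)^\alpha(1-it)^{1-\alpha}x_\alpha .
\]
This is real for real $t$, and $y(0)=x$. Analytic continuation around $\pm i$ multiplies $y$ by $h^{\pm1}$.
Hence $\ga=\tau(y)$ is entire. By its growth it is a polynomial, with $\deg\ga_j\le e_j$.

We claim that $\ga$ has no affine lift $a+tb$. Choose an $H^0$-invariant polynomial $f$ with $f(hx)\ne f(x)$.
If there were such a lift, then for each real $t$ the number $f(y(t))$ would be the value of one of the
finitely many polynomials $f(g(a+tb))$, $g\in H$. By analyticity $f(y)$ would be a polynomial. Continuation
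around $i$ would then give $f(hx)=f(x)$. This proves the claim.

Let $\omega$ be given. We may assume $\omega(s)\ge s$. Choose $\ep_\nu\in(0,1)$ with
$2^{\nu^2}\omega(2\nu\ep_\nu)\to0$. The polynomials $\ga_\nu(t)=\ep_\nu\cdot\ga(t/\ep_\nu)$ have bounded
coefficients. So \eqref{eq:bumps} defines a $C^\infty$-curve $c^*$ in $\tau(N_v)$, and $c=\pi\circ c^*$ is a
$C^\infty$-curve in $\si(V)$.

Suppose that $c$ has a $C^{1,\omega}$-lift near $0$. We may assume that it passes through $v$ at $0$. Its slice
component in the chart \eqref{eq:chart} is a $C^{1,\omega}$-lift $\phi$ of $c^*$. For large $\nu$ the curve
\[
\phi_\nu(s)=2^{\nu^2}\ep_\nu^{-1}\phi(t_\nu+\ep_\nu s)
\]
lifts $\ga$ on $|s|\le\nu$. There the oscillation of $\phi_\nu'$ is at most
$C2^{\nu^2}\omega(2\nu\ep_\nu)$, which tends to $0$. Since $\|\phi_\nu\|=\|y\|$, a subsequence converges to an
affine lift of $\ga$. This contradicts the claim, and Theorem~\ref{thm:main} is proved. \qed

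\subsection{Proof of Proposition~\ref{prop:kd}}
The isotropy groups are trivial or $\on{U}(1)$. We have $\si(x,y)=(|x|^2,x\bar y,|y|^2)$, with image
$\{(a,b,a'):a,a'\ge0,\ aa'=|b|^2\}$. For real $s$ let $u=(s-i)/(s+i)$. For small $r>0$ define a curve in
$\si(V)$ by
\[
\Gamma_r(s)=(1+s^2)^3\Big(|u^3-r^3|^2,\ \ r^2(u+ru^{-2}),\ \ r^4\frac{|u^3+r|^2}{|u^3-r^3|^2}\Big).
\]
The last entry in the bracket equals $r^4\big(1+r^2+(r+r^3)(u^3+u^{-3})\big)+r^8\beta_r(u)$, where $\beta_r$
is bounded in $C^\infty$ of the unit circle. For $|j|\le3$, the function $(1+s^2)^3u^j$ is a polynomial of
degree $6$. So $\Gamma_r$ is the sum of a polynomial of degree at most $6$, with bounded coefficients, and a
remainder whose $j$th derivative is $O(r^8(1+|s|)^{6-j})$.

Let $\eta=r^{7/2}$. Since $r^8\eta^{-2}=r$, the curves $\eta^6\Gamma_r(t/\eta)$ are bounded in $C^8([-1,1])$.
Insert them in \eqref{eq:bumps}, with $r=r_\nu$ so small that $2^{\nu^2}r^{1/2}\to0$. This gives a $C^8$-curve $c$.

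Suppose that $\overline c$ is a $C^{3,1}$-lift. Then $2^{\nu^2}\eta^{-3}\overline c(t_\nu+\eta s)$ lifts
$\Gamma_r$ on $|s|\le1$. Its third derivative has Lipschitz constant $O(2^{\nu^2}\eta)=o(r^3)$. Write its cubic
Taylor polynomial as $(s+i)^3(p(u),q(u))$, with $p$ and $q$ of degree at most $3$. Put
$p^*(u)=u^3\overline{p(1/\bar u)}$, and define $q^*$ likewise. Up to polynomials of degree at most $6$ with
coefficients $o(r^3)$, we get
\[
pp^*=(u^3-r^3)(1-r^3u^3),\qquad pq^*=r^3u+r^2u^4,\qquad p^*q=r^2u^2+r^3u^5 .
\]
By Hurwitz's theorem $pp^*$ has three zeros $r\zeta_j$, where the $\zeta_j$ tend to the three cube roots of
unity. Two of them, say $r\zeta_1$ and $r\zeta_2$, are both zeros of $p$ or both zeros of $p^*$. So the divided
difference of $pq^*$ or of $p^*q$ at these two points vanishes. But these divided differences are $r^3(1+o(1))$
and $r^3(\zeta_1+\zeta_2+o(1))$, and $|\zeta_1+\zeta_2|\to1$. This is a contradiction. \qed

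\section{Proof of Theorem~\ref{thm:twice}}\label{sec:twice}

We follow the division into flat and nonflat points used in \cite{KLMR3} and \cite{PR}. By induction on the size
of $G$ we prove a stronger statement: every $c\in C^{2d}(I,\si(V))$ has a twice differentiable lift $\phi$ with
\begin{equation}\label{eq:speed}
\|\phi'\|\le Cs_c,\qquad C=C(G\acts V).
\end{equation}
We may assume $V^G=0\ne V$, so that $d\ge2$. If $c(t_0)\ne0$, then the reduction of $c$, the induction hypothesis,
and \eqref{eq:dist} give such a lift near $t_0$.

\subsection{Expansion at a zero}
Let $c(t_0)=0$, and say $t_0=0$. For $a\ge0$, let $\cC^a$ be the class of germs that are $C^{2d}$ off $0$ and have
the form $P+R$, with $P$ a polynomial, $R(0)=0$, and $R^{(j)}=o(|t|^{a-j})$ for $0\le j\le2d$. This class is stable
under composition with analytic maps. If $f\in\cC^a$ is $O(|t|^l)$ for an integer $l\le a$, then
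$t^{-l}f\in\cC^{a-l}$.

A curve of class $\cC^2$ in an orbit space that vanishes at $0$ has $i$th component $O(|t|^{d_i})$. Indeed, the
squared norm of the corresponding orbit is a nonnegative function in $\cC^2$ that vanishes at $0$, so it is $O(t^2)$.

Since $c\in\cC^{2d}$, it follows that $\tilde c=t^{-1}\cdot c$ is in $\cC^d$. Choose $v$ over $\tilde c(0)$. The
reduction $\tilde c^*$ at $v$ is in $\cC^d$ and vanishes at $0$. Since $e_i\le d$, the curve
$\hat c=t^{-1}\cdot\tilde c^*$ is in $\cC^0$. Choose $w\in N_v$ over $\hat c(0)$. The reduction $\hat c^*$ at $w$ is
in $\cC^0$ and vanishes at $0$. (A reduction at the zero vector changes nothing.) Hence the curves
$t\mapsto\hat c^*(\de t)$ tend to $0$ in $C^{2d}([1/2,2])$ as $\de\to0$.

By \cite[Theorem 1 and Remark 1]{PR}, a $C^{d-1,1}$-curve has a lift on any relatively compact subinterval, with a
Lipschitz constant that tends to zero with the $C^{d-1,1}$-norm of the curve. Therefore
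\begin{equation}\label{eq:small}
s_{\hat c^*}(t)=o(1/|t|)\qquad(t\to0).
\end{equation}

\subsection{Nonflat zeros}
Suppose that $(v,w)\ne(0,0)$. Then $(G_v)_w$ is smaller than $G$. By induction, $\hat c^*$ has a twice
differentiable lift $x$ on either side of $0$ that satisfies \eqref{eq:speed}. We have $x=o(1)$, and $x'=o(1/|t|)$ by
\eqref{eq:small}. Thus
\[
\phi(t)=tv+t^2(w+x(t))
\]
lifts $c$, and $\phi'(t)=v+2tw+o(t)$. So $\phi$ is twice differentiable, also at $0$. These expansions show that
$|(\|\phi\|)'|/\|\phi'\|\to1$ as $t\to0$. Since $s_c\ge|(\|\phi\|)'|$ off $0$, and $s_c(0)=\|v\|$, we get
$\|\phi'\|\le2s_c$ near $0$.

\subsection{Flat zeros}
Call a zero \emph{flat} if $v=w=0$. This means that the squared norm of the orbit $c(t)$ has vanishing $4$-jet there.
So the flat zeros form a closed set $F$. By Lemma~\ref{lem:glue}, the local lifts found above combine to a twice
differentiable lift $\phi$ on $I\setminus F$ that satisfies \eqref{eq:speed}. Put $\phi=0$ on $F$.

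Let $t_0\in F$, and again say $t_0=0$. Then $\phi(t)=o(t^2)$, so $\phi'(0)=0$. Hence $\phi$ is differentiable and
\eqref{eq:speed} holds on all of $I$. Moreover $c=t^2\cdot\hat c^*$, and so \eqref{eq:small} gives $s_c(t)=o(|t|)$.
By \eqref{eq:speed}, $\phi'(t)=o(|t|)$. Thus $\phi''(0)$ exists and equals $0$. \qed

\end{document}
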